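\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\JJ}{\mathbb{J}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\sff}{\mathrm{I\!I}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\Ric}{Ric}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\title[Allen--Cahn near degenerate minimal hypersurfaces]{Degenerate minimal hypersurfaces and the Allen--Cahn equation: index, multiplicity, and effective area}
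\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chodosh--Mantoulidis showed that Allen--Cahn solutions with bounded energy and Morse index can converge with multiplicity only to minimal surfaces that carry a positive Jacobi field. This is now known in ambient dimensions $3$ through $7$. We determine what happens when such a field is present. Outside of some highly degenerate cases, an explicit geometric criterion, valid in all dimensions, decides between two alternatives: either all solutions have multiplicity at most one, whatever their energy and index, or every multiplicity $m$ allowed by parity is attained with index at most $m$. It follows that in dimensions $3$ through $7$ multiplicity one holds, for two-sided components, at \emph{every} metric of a generic path, and that it fails for an open set of two-parameter families. The remaining cases admit no criterion in terms of the metric alone: we exhibit an area-minimizing hypersurface, in an analytic metric, for which the answer depends on the double-well potential.
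\end{abstract}

\maketitle

\section{Introduction}

Minimal hypersurfaces can be constructed as singular limits of solutions to the Allen--Cahn equation
\begin{equation}\label{eq:ac}
S(u)\triangleq\eps^2\Delta_g u-W'(u)=0 .
\end{equation}
The min-max theory of Guaraco \cite{Gua18} and Gaspar--Guaraco \cite{GG18} supplies solutions with bounded energy and Morse index. Several transition layers may collapse onto one hypersurface as $\eps\searrow0$, and it is a basic problem to decide when this happens.

Building on work of Wang--Wei \cite{WW19a}, Chodosh--Mantoulidis \cite{CM20} found a necessary condition on $3$-manifolds. It was extended to dimension $4$ through the works of Wang--Wei \cite{WW19b} and Florit-Simon--Serra \cite{FSS25}, and recently up to dimension $7$ by Liu--Luo--Wang--Wei--Wei--Wu \cite{LLW26}.

\begin{theo}[{\cite[Theorem 4.1]{CM20}; \cite[Theorem 1.4 and its proof]{LLW26}}]\label{theo:known}
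Let $(M^n,g)$ be closed, $3\le n\le7$. If $\Sigma$ occurs with multiplicity at least two in a limit of solutions of \eqref{eq:ac} with bounded energy and index, then $\Sigma$ (or its two-sided double cover, if $\Sigma$ is one-sided) carries a positive Jacobi field.
\end{theo}

This gives multiplicity one for bumpy metrics; see Zhou \cite{Zho20} for the Almgren--Pitts counterpart. When there is no index bound, Guaraco--Marques--Neves \cite{GMN19} ruled out multiplicity on two-sided strictly stable hypersurfaces, while del Pino--Kowalczyk--Wei--Yang \cite{dPKWY10} produced it on certain unstable ones.

These results say nothing about the hypersurfaces that Theorem \ref{theo:known} singles out, the \emph{degenerate stable} ones. Wang--Zhou \cite{WZ22} constructed special metrics for which such a hypersurface realizes a min-max width with multiplicity two. To our knowledge, there has been no general result in either direction. Our contributions are the following.
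\begin{enumerate}
\item Outside of some highly degenerate cases, we replace the necessary condition of Theorem \ref{theo:known} by a necessary and sufficient one.
\item We deduce that, for two-sided components, multiplicity one fails in codimension exactly two. Bumpiness already fails in codimension one.
\item We show that the highly degenerate cases cannot all be decided from the metric.
\end{enumerate}

\subsection{Notation}

Throughout, $(M^n,g)$ is closed and $n\ge3$. Hypersurfaces are smooth, closed, connected and embedded. As in \cite{CM20}, the potential $W\in C^\infty(\RR)$ is even, nonnegative, and vanishes only at $\pm1$, with $W''(\pm1)=2$, $W''(0)\ne0$, and $uW'(u)<0$ for $0<|u|<1$. Solutions take values in $[-1,1]$. We set
\[
e\triangleq\tfrac\eps2|\nabla u|^2+\eps^{-1}W(u),\qquad E_\eps[u]\triangleq\int e,\qquad h_0\triangleq\int_{-1}^1\sqrt{2W},
\]
and write $\ind(u)$, $\nul(u)$ for the index and nullity of $u$ as a critical point of $E_\eps$.

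Let $u_i$ solve \eqref{eq:ac} near $\Sigma$, with $\eps_i\to0$. We say that $\Sigma$ \emph{occurs with multiplicity $m$} if the energy measures converge, near $\Sigma$, to $mh_0$ times the area measure of $\Sigma$. We say that $u_i$ \emph{concentrates on} $\Sigma$ if $|u_i|\to1$ locally uniformly on $\mathcal O\setminus\Sigma$ for some neighborhood $\mathcal O$ of $\Sigma$. The first property implies the second, by \cite[Theorem 1]{HT00} and \cite[Appendix B]{Gua18}.

The mean curvature of a two-sided hypersurface is the divergence of its unit normal $\nu$. Its Jacobi operator is $J=-\Delta-V$, where $V=|\sff|^2+\Ric(\nu,\nu)$. Suppose that $\Sigma$ is two-sided, minimal, and carries a positive Jacobi field. Then $J\ge0$ and this field spans $\ker J$. Hence
\begin{equation}\label{eq:iso}
(f,c)\mapsto Jf-c\quad\text{is an isomorphism}\quad\{f\in C^{l+2,\theta}:\textstyle\int f=0\}\times\RR\to C^{l,\theta}.
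\end{equation}
By the implicit function theorem (cf.\ \cite{BBN10}), the constant mean curvature hypersurfaces close to $\Sigma$ form a foliation $\{\Sigma_t\}_{|t|\le\tau}$ of a neighborhood $N$, with $\Sigma_0=\Sigma$. We shrink $\tau$ whenever convenient. In orthogonal coordinates $(y,t)$,
\[
g=\phi^2\,dt^2+g_t,\qquad\phi>0 .
\]
If $H(t)$ and $J_t$ denote the mean curvature and Jacobi operator of $\Sigma_t$, then
\begin{equation}\label{eq:lapse}
J_t\phi=H'(t),\qquad\tfrac{d}{dt}|\Sigma_t|=H(t)\int_{\Sigma_t}\phi,\qquad H(0)=H'(0)=0 .
\end{equation}
We say that $\Sigma$ has \emph{order} $k\ge2$ if $\frac d{dt}|\Sigma_t|=at^k+O(t^{k+1})$ with $a\ne0$. Finally, put
\[
D(t)\triangleq\int_{\Sigma_t}|\nabla_{\Sigma_t}\log\phi|^2,\qquad d_1\triangleq D'(0),\qquad d_2\triangleq D''(0).
\]

\subsection{Main results}

\subsubsection{A criterion for multiplicity}

\begin{defi}\label{defi:table}
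A two-sided minimal hypersurface with a positive Jacobi field is called \emph{simple} or \emph{splitting} according to the following table.
\[
\begin{array}{l|l|l}
 &\text{simple}&\text{splitting}\\ \hline
k=2&\text{always}&\text{never}\\
k=3&a>0&a<0\\
k\ge4\text{ even}&ad_1>0&ad_1<0,\text{ or }d_1=0\ne d_2\\
k\ge5\text{ odd}&a>0\text{ and }(d_1\ne0\text{ or }d_2>0)&a<0,\text{ or }d_1=0>d_2\\
H\equiv0&d_1\ne0\text{ or }d_2>0&d_1=0>d_2
\end{array}
\]
These conditions do not depend on the parametrization or orientation of the foliation.
\end{defi}

\begin{theo}[Multiplicity along degenerate stable hypersurfaces]\label{theo:main}
Let $\Sigma\subset(M^n,g)$, $n\ge3$, be a two-sided minimal hypersurface with a positive Jacobi field.
\begin{enumerate}
\item If $\Sigma$ is simple, then every sequence of solutions that concentrates on $\Sigma$ satisfies
\begin{equation}\label{eq:one}
\limsup_{i\to\infty}\int_Ne\le h_0|\Sigma| .
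\end{equation}
No bound on the energy or index is assumed.
\item Suppose that $\Sigma$ is splitting. Let $m\ge2$, with $m$ even if $\Sigma$ does not separate $M$. For all small $\eps$ there is a solution $u_\eps$ on $M$ with $\ind(u_\eps)+\nul(u_\eps)\le m$, whose energy measure converges to $mh_0$ times the area measure of $\Sigma$ as $\eps\searrow0$.
\end{enumerate}
\end{theo}

Together with Theorem \ref{theo:known}, this gives the following.

\begin{coro}\label{coro:iff}
Let $3\le n\le7$ and let $\Sigma$ be a minimal hypersurface. Let $\check\Sigma$ be $\Sigma$ if it is two-sided, and its two-sided double cover otherwise. If $\check\Sigma$ has a positive Jacobi field, assume that it appears in the table. Then $\Sigma$ occurs with multiplicity at least two for some sequence of solutions with bounded energy and index if and only if $\check\Sigma$ has a positive Jacobi field and is splitting.
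\end{coro}

\subsubsection{Multiplicity one in families of metrics}

In a generic path of metrics, the only degenerate stable two-sided hypersurfaces are folds ($k=2$). Theorem \ref{theo:known} allows multiplicity on them, and Theorem \ref{theo:main} excludes it.

\begin{coro}[Multiplicity has codimension two]\label{coro:families}
Let $M^n$ be a closed manifold.
\begin{enumerate}
\item If $3\le n\le7$, there is a residual set of smooth paths of metrics such that, at every metric of the path, every two-sided component of every limit of solutions with bounded energy and index has multiplicity one.
\item If $n\ge3$, there is a nonempty open set of smooth two-parameter families of metrics, each of which contains a metric with a two-sided minimal hypersurface that occurs with every multiplicity $m\ge2$, for solutions of bounded energy and index at most $m$.
\end{enumerate}
\end{coro}

\subsubsection{Dependence on the potential}

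The table does not involve $W$. One would like to complete it to a geometric criterion for all hypersurfaces, at least in analytic metrics. This is impossible.

\begin{theo}\label{theo:potential}
For each $n\ge3$ there are a real analytic metric on the torus $T^n$ and a hypersurface $\Sigma$, minimizing area in its homology class, with the following properties.
\begin{enumerate}
\item If $W=\frac14(1-u^2)^2$, then $\Sigma$ occurs with multiplicity two for a sequence of stable solutions.
\item If $W=\frac2{\pi^2}(1+\cos\pi u)$ on $[-1,1]$, then \eqref{eq:one} holds for every sequence that concentrates on $\Sigma$.
\end{enumerate}
\end{theo}

In particular, the theorem of \cite{GMN19} extends from strictly stable hypersurfaces to quartic minima of $|\Sigma_t|$, but not to all area minimizers.

\begin{rema}
The table omits two cases. In the first, $d_1=d_2=0$, and either $H\equiv0$, or $k\ge4$ is even, or $k\ge5$ is odd with $a>0$. The example in Theorem \ref{theo:potential} is of this kind. In the second, $H$ vanishes to infinite order but not identically. We also do not treat the singular limits that can appear when $n\ge8$. Theorem \ref{theo:known} is used only in Corollaries \ref{coro:iff} and \ref{coro:families}(1).
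\end{rema}

\subsection{The one-dimensional heteroclinic solution}

Let $\HH$ be the odd increasing solution of $\HH''=W'(\HH)$ with limits $\pm1$. It satisfies $1-|\HH(s)|=A_0e^{-\sqrt2|s|}+O(e^{-2\sqrt2|s|})$ for some $A_0>0$, and $\int\HH'^2=h_0$. Put $L\triangleq\partial_s^2-W''(\HH)$. If $r$ is bounded and $\int r\HH'=0$, then $Lv=r$ is solved by
\begin{equation}\label{eq:green}
v(s)=\HH'(s)\int_0^s\HH'(x)^{-2}\int_{-\infty}^xr\HH'\,dx,\qquad|v(s)|\le C\int e^{-\sqrt2|s-x|}|r(x)|\,dx .
\end{equation}
This formula preserves the class $\cS$ of functions all of whose derivatives are $O((1+|s|)^Ce^{-\sqrt2|s|})$. Following \cite{dPKW13} and \cite[Section 5]{CM20}, let $\JJ\in\cS$ be the odd solution of $L\JJ=s\HH'$. Since $L\HH'=0$ and $L\HH''=W'''(\HH)\HH'^2$, integration by parts gives
\begin{equation}\label{eq:identities}
\int(2-W''(\HH))\HH'e^{\pm\sqrt2s}=4A_0,\qquad\int W'''(\HH)\JJ\HH'^2=\int s\HH'\HH''=-\tfrac12h_0 .
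\end{equation}
We set $\kappa_j\triangleq h_0^{-1}\int s^j\HH'^2$, $\kappa_*\triangleq h_0^{-1}\int s\HH'\JJ$, and $\lambda\triangleq|\log\eps|^2$. We write $O(\eps^\infty)$ for a quantity smaller than every power of $\eps$.

\subsection{Organization of the paper}

In Section \ref{sec:effective} we attach an approximate transition layer to each leaf $\Sigma_t$ and compute its energy, the \emph{effective area}. Layers attract each other, so they can stay apart only if the effective area holds them apart. Section \ref{sec:one} proves Theorem \ref{theo:main}(1). Section \ref{sec:many} proves Theorem \ref{theo:main}(2), using a gluing construction deferred to Section \ref{sec:gluing}. The corollaries and Theorem \ref{theo:potential} are proven in Section \ref{sec:applications}.

\section{From phase transitions to an effective area}\label{sec:effective}

Expansions of the following type go back to \cite{PR03,dPKW13}. Let $\Gamma$ range over a family of normal graphs over $\Sigma$ that is small in $C^2$ and bounded in every $C^l$. In Fermi coordinates $(y,z)$ about $\Gamma$ we have $\Delta_g=\partial_z^2+H_z\partial_z+\Delta_z$, with $H_z=H_\Gamma-Vz+O(z^2)$. Write $s=z/\eps$. Let $\mathcal A_j[\Gamma]$ be the $j$-th derivative at $z=0$ of the area of the parallel hypersurface at distance $z$. Thus $\mathcal A_2[\Gamma]=\int_\Gamma(H_\Gamma^2-V)$. Fix an even cutoff $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$, and put $Z[\Gamma]\triangleq\chi(s/\lambda)\HH'(s)$.

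\begin{lemm}\label{lemm:profile}
There are functions $v_j(y,s)$ and $P_j(y)$ such that
\begin{align*}
U[\Gamma]&\triangleq\chi(s/\lambda)\Big(\HH+\sum_{j=2}^5\eps^jv_j\Big)+(1-\chi(s/\lambda))\operatorname{sgn}s,&\cH[\Gamma]&\triangleq H_\Gamma+\sum_{j=2}^4\eps^jP_j
\end{align*}
satisfy $|U[\Gamma]|\le1$ and
\begin{equation}\label{eq:profile}
S(U[\Gamma])=\eps\,\cH[\Gamma]\,Z[\Gamma]+O(\eps^6).
\end{equation}
Each $v_j$ is a finite combination of elements of $\cS$. Its coefficients, and the $P_j$, are smooth functions of a finite jet of $\Gamma$ at $y$. The bound on the remainder persists under differentiation in $y$, $s$ and $\Gamma$. Moreover $v_2=V\JJ$, $P_2=\frac{\kappa_2}2\partial_z^2H_z|_{z=0}+c_WH_\Gamma V$ for a constant $c_W$, and
\begin{equation}\label{eq:energy}
h_0^{-1}E_\eps[U[\Gamma]]=|\Gamma|+\frac{\kappa_2}2\eps^2\mathcal A_2[\Gamma]+\eps^4\Big(\frac{\kappa_4}{24}\mathcal A_4[\Gamma]+\kappa_*\int_\Gamma\big(\tfrac12V^2-H_\Gamma^2V\big)\Big)+O(\eps^5).
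\end{equation}
\end{lemm}

\begin{proof}
Expand $W'$ and the coefficients of $\Delta_g$ in powers of $\eps$, with $z=\eps s$. The coefficient of $\eps$ in $S(U)$ is $H_\Gamma\HH'$. That of $\eps^2$ is $Lv_2-Vs\HH'$, which vanishes for $v_2=V\JJ$. For $j\ge3$, the coefficient of $\eps^j$ is $Lv_j+r_j$, where $r_j$ is determined by the earlier terms and has the form described in the statement. Set $P_{j-1}=h_0^{-1}\int r_j\HH'\,ds$ and solve $Lv_j=P_{j-1}\HH'-r_j$ with $\int v_j\HH'\,ds=0$. The formula for $P_2$ follows from
\[
r_3=H_\Gamma\partial_sv_2+\tfrac12s^2\HH'\,\partial_z^2H_z|_{z=0}.
\]
The Taylor remainders are $O(\eps^6(1+|s|)^Ce^{-\sqrt2|s|})$, and the cutoff contributes $O(\eps^\infty)$. On $|s|\le2\lambda$ the correction $v=\sum\eps^jv_j$ is smaller than $1-|\HH|$, so $|U|\le1$.

Let $\mathcal J(y,z)$ be the area element of the parallel hypersurfaces. Up to $O(\eps^\infty)$, the energy of $\HH(s)$ is $\iint\HH'^2\mathcal J(y,\eps s)\,ds\,dy$. This produces the terms $|\Gamma|$, $\mathcal A_2$ and $\mathcal A_4$. Since $\int v\HH'\,ds=0$, the first variation in the direction $v$ is
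\[
-\eps\iint\partial_z\mathcal J\,\HH'v\,ds\,dy=-\eps^4h_0\kappa_*\int_\Gamma(H_\Gamma^2-V)V+O(\eps^5).
\]
Half of the second variation is $-\frac12\eps^4\iint v_2Lv_2+O(\eps^5)=-\frac12\eps^4h_0\kappa_*\int_\Gamma V^2+O(\eps^5)$. Higher terms are $O(\eps^6)$.
\end{proof}

Now let $\Gamma_t$ be the normal graph of $\eps^2f_2+\eps^3f_3+\eps^4f_4$ over $\Sigma_t$. Using \eqref{eq:iso} on $\Sigma_t$, we choose successively functions $f_j$ of mean zero and constants $\mu_j(t)$, smooth in $t$, so that
\[
\cH[\Gamma_t]=\mu(t,\eps)+O(\eps^5),\qquad\mu(t,\eps)\triangleq H(t)+\sum_{j=2}^4\eps^j\mu_j(t).
\]
The first of these equations is $J_tf_2-\mu_2=-P_2$. Set $U_t\triangleq U[\Gamma_t]$.

Expanding \eqref{eq:energy} about $\Sigma_t$, we find $h_0^{-1}E_\eps[U_t]=F(t,\eps)+O(\eps^5)$, where
\begin{align}
F(t,\eps)&\triangleq|\Sigma_t|+\eps^2F_2(t)+\eps^4F_4(t),\notag\\
F_2&=\frac{\kappa_2}2\mathcal A_2[\Sigma_t]=\frac{\kappa_2}2\Big(D(t)+H'(t)\int_{\Sigma_t}\phi^{-1}+H(t)^2|\Sigma_t|\Big),\label{eq:F2}\\
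F_4&=\frac{\kappa_4}{24}\mathcal A_4+\kappa_*\int\big(\tfrac12V^2-H^2V\big)+\frac12\int\big(f_2J_tf_2+H^2f_2^2\big)+\frac{\kappa_2}2\,\delta\mathcal A_2(f_2).\label{eq:F4}
\end{align}
All terms are evaluated on $\Sigma_t$, and $\delta\mathcal A_2$ is the first variation of $\mathcal A_2$. For the second equality in \eqref{eq:F2}, divide $J_t\phi=H'$ by $\phi$ and integrate. We call $F$ the \emph{effective area} and write $F'=\partial_tF$.

\begin{lemm}\label{lemm:mu}
$F'=c(t,\eps)\,\mu+O(\eps^5)$, where $c(t,\eps)=\int_{\Sigma_t}\phi+O(\eps)$.
\end{lemm}

\begin{proof}
Put $c=-h_0^{-1}\int Z[\Gamma_t]\,\partial_tU_t$. It has an expansion in powers of $\eps$ with coefficients smooth in $t$ and leading term $\int_{\Sigma_t}\phi$. By \eqref{eq:profile} and $\int|\partial_tU_t|\le C$,
\[
\tfrac d{dt}E_\eps[U_t]=-\eps^{-1}\int S(U_t)\,\partial_tU_t=h_0c\mu+O(\eps^5).
\]
Integrate in $t$ and compare the coefficients of $\eps^0,\dots,\eps^4$.
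\end{proof}

Set $b_1\triangleq F_2'(0)$ and $b_2\triangleq F_2''(0)$. By \eqref{eq:F2},
\begin{equation}\label{eq:b}
b_1=\tfrac12\kappa_2d_1,\quad b_2=\tfrac12\kappa_2d_2\qquad\text{if $k\ge4$ or $H\equiv0$.}
\end{equation}

\section{Phase transitions with multiplicity one}\label{sec:one}

Let $u=u_i$ concentrate on $\Sigma$, with $N\subset\mathcal O$. Integrals in this section are over $N$, and $E\triangleq\int e$. Since $W''(\pm1)>0$, the maximum principle and interior estimates show that $1-|u|$ and $|\nabla u|$ are $O(\eps^\infty)$ on compact subsets of $\mathcal O\setminus\Sigma$, and in particular on $\partial N$.

\subsection{First variation estimates}

Write
\[
\xi\triangleq\tfrac\eps2|\nabla u|^2-\eps^{-1}W(u),\qquad\vartheta\triangleq\eps|\nabla_{\Sigma_t}u|^2,\qquad Y\triangleq\int(\vartheta+|\xi|).
\]
The next lemma is a variant of Modica's inequality \cite{Mod85}; cf.\ \cite[Section 3]{HT00}.

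\begin{lemm}\label{lemm:modica}
On $N$ we have $\xi\le C\eps(1-u^2)+O(\eps^\infty)$. Moreover, $\int\xi_+\le C\eps^2(1+E)$.
\end{lemm}

\begin{proof}
Choose $C_0>0$ with $\Ric\ge-C_0$, and put $G(u)=C_0\eps^2(1-u^2)$. Work in the metric $\eps^{-2}g$ and consider $P=\frac12|\nabla u|^2-W(u)-G(u)$. At a positive interior maximum of $P$ we would have $\nabla u\ne0$ and $\nabla^2u(\nabla u,\cdot)=(W'+G')\,du$, so that $|\nabla^2u|^2\ge(W'+G')^2$. As $G'W'\ge0$, Bochner's formula would give
\[
\Delta P\ge(W'+G')G'-(G''+C_0\eps^2)|\nabla u|^2\ge C_0\eps^2|\nabla u|^2>0 .
\]
This is impossible, so $P\le O(\eps^\infty)$, which is the first claim.

Testing \eqref{eq:ac} with $u$ gives $-\int uW'(u)\le2\eps E+O(\eps^\infty)$. Since $1-u^2\le C(W-uW')$ on $[-1,1]$, the second claim follows.
\end{proof}

\begin{lemm}\label{lemm:stress}
If $\tau$ is small and $|t_*|\le\tau$, then for large $i$, with $C$ independent of $\tau$,
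\[
Y\le C\int|t-t_*|\,|H(t)|\,e+C\eps^2(1+E),\qquad\Big|\int\phi H(t)\,e\Big|\le CY+O(\eps^\infty).
\]
\end{lemm}

\begin{proof}
The tensor $T=e\,g-\eps\,du\otimes du$ is divergence free, and $T(\nu,\nu)=\vartheta-\xi$. For $X=\eta(t)\partial_t$ we have
\[
\tfrac12\mathcal L_Xg=(\eta'+\eta\,\partial_t\log\phi)\,\nu^\flat\otimes\nu^\flat+\eta\phi\,\sff_{\Sigma_t}.
\]
There are no mixed normal--tangential terms. The divergence theorem therefore gives
\[
\Big|\int\eta'(\vartheta-\xi)+\eta\phi H(t)\,e\Big|\le C\sup|\eta|\cdot Y+O(\eps^\infty).
\]
The choice $\eta=1$ is the second claim. For the first, take $\eta=t-t_*$, use $Y=\int(\vartheta-\xi)+2\int\xi_+$ and Lemma \ref{lemm:modica}, and absorb $C\tau Y$.
\end{proof}

\begin{lemm}\label{lemm:thin}
Suppose that $t_*=t_*(i)\to0$, that $H(t_*)=O(\eps)$, and that $\int(t-t_*)^2e\le C\eps^2(1+E)$. Then \eqref{eq:one} holds.
\end{lemm}

\begin{proof}
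By Lemma \ref{lemm:modica}, $e\le C/\eps$. Splitting $N$ at $|t-t_*|=R\eps$ gives $E\le CR+CR^{-2}(1+E)$. Hence $E\le C$, and the energy in $\{|t-t_*|\ge R\eps\}$ is at most $CR^{-2}$. Since $|t-t_*||H(t)|\le C\eps^2+C(t-t_*)^2$, Lemma \ref{lemm:stress} gives $Y\le C\eps^2$.

It follows that the functions $u(y,t_*+\eps s)$ are bounded in $H^1_{\rm loc}(\Sigma\times\RR)$. Along a subsequence realizing $\limsup E$, they converge in $L^2_{\rm loc}$ to a distributional solution of $\partial_s^2v=\phi(y,0)^2W'(v)$. For a.e.\ $y$, the function $v(y,\cdot)$ solves this ODE with finite energy. It is therefore $\pm1$ or $\pm\HH(\phi(y,0)s-c)$. Since $e=2W/\eps+\xi$ and $\int|\xi|\to0$,
\[
\limsup E=\int_\Sigma\int_\RR2W(v)\,\phi(y,0)\,ds\,dy\le h_0|\Sigma|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}(1) for $k=2$]
Here $H$ has one sign and $|H(t)|$ is comparable to $t^2$. By Lemma \ref{lemm:stress} with $t_*=0$,
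\[
\int t^2e\le CY+O(\eps^\infty)\le C\tau\int t^2e+C\eps^2(1+E).
\]
For small $\tau$, Lemma \ref{lemm:thin} applies.
\end{proof}

\subsection{Sliding heteroclinic barriers}

The other cases use sliding, as in \cite[Section 4.2]{CM20} and \cite{GMN19}. The accuracy of $U_t$ takes the place of strict stability.

\begin{lemm}\label{lemm:barrier}
There are constants $K$ and $C_1$ such that the following holds for small $\eps$, with $\sigma\triangleq C_1\eps^6$. If $F'(t,\eps)\ge K\eps^5$, then $S(U_t-\sigma)>0$. If $F'(t,\eps)\le-K\eps^5$, then $S(U_t+\sigma)<0$.
\end{lemm}

\begin{proof}
We prove the first statement; the second is symmetric. For large $K$, Lemma \ref{lemm:mu} gives $\mu\ge cK\eps^5$. By \eqref{eq:profile},
\[
S(U_t-\sigma)=\eps\mu Z[\Gamma_t]+W''(U_t)\sigma+O(\eps^6+\sigma^2).
\]
Where $W''(U_t)\ge1$, this is positive once $C_1$ is large. Elsewhere $Z[\Gamma_t]\ge c>0$, and it is positive once $K$ is large.
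\end{proof}

\begin{prop}\label{prop:sliding}
Suppose that one of the following holds on $[-\tau,\tau]$ for all small $\eps$:
\begin{enumerate}
\item[(i)] there are $t_*(\eps)\to0$ and a constant $C$ such that $\pm F'\ge K\eps^5$ wherever $\pm(t-t_*)\ge C\eps$;
\item[(ii)] $|F'|\ge K\eps^5$ everywhere.
\end{enumerate}
Then \eqref{eq:one} holds.
\end{prop}

\begin{proof}
Assume (i). After a change of sign, $u\to1$ on $\{t>0\}$. Then $u>U_{\tau/2}-\sigma$ on $N$, and $u>U_t-\sigma$ on $\partial N$ whenever $|t|\le\tau/2$. Decrease $t$ from $\tau/2$ to $t_*+C\eps$. A strict subsolution cannot touch $u$ from below at an interior point, so $u>U_{t_*+C\eps}-\sigma$.

In the same way, we slide the subsolutions $-U_t-\sigma$ upward from $t=-\tau/2$, below whichever of $\pm u$ tends to $1$ on $\{t<0\}$. Altogether,
\begin{equation}\label{eq:decay}
1-|u|\le Ce^{-c|t-t_*|/\eps}+\sigma\quad\text{on }N .
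\end{equation}
By Lemma \ref{lemm:modica}, $e\le C\eps^{-1}(1-|u|)+O(\eps^\infty)$, so $\int(t-t_*)^2e\le C\eps^2$. Also, $F'$ has a zero within $C\eps$ of $t_*$, and $H=O(\eps^2)$ at that zero. Thus $H(t_*)=O(\eps)$, and Lemma \ref{lemm:thin} applies.

In case (ii), one of the two families slides across all of $[-\tau/2,\tau/2]$. Then \eqref{eq:decay} holds with $t_*=0$, and we conclude as before.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}(1) in the remaining cases]
Write $F'=\frac d{dt}|\Sigma_t|+\eps^2\beta$, where $\beta=F_2'+\eps^2F_4'$, and take $\tau$ small. In view of \eqref{eq:b} there are four cases.

\emph{Case 1: $k=3$ and $a>0$.} Then $F'$ has a zero $t_*\to0$, and $F''\ge ct^2-C\eps^2$. Hence $F'(t)/(t-t_*)\ge\frac c{12}(t-t_*)^2-C\eps^2$, which is at least $\eps^2$ once $|t-t_*|\ge C'\eps$. So (i) holds.

\emph{Case 2: $k\ge5$ is odd, $a>0$ and $b_1\ne0$.} The $t$-derivative of $F'/|\beta|=|\beta|^{-1}\frac d{dt}|\Sigma_t|\pm\eps^2$ is at least $c|t|^{k-1}$. The zero $t_*$ of this function has size comparable to $\eps^{2/k}$, so the derivative is at least $c\eps^2$ on $|t-t_*|\le\eps$. Again (i) holds.

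\emph{Case 3: $b_1=0<b_2$, and either $H\equiv0$ or $k\ge5$ is odd with $a>0$.} Then $F''\ge c\eps^2$ and $F'(0,\eps)=O(\eps^4)$. So (i) holds with $t_*=0$.

\emph{Case 4: $k\ge4$ is even with $ab_1>0$, or $H\equiv0$ with $b_1\ne0$.} Then $|F'|\ge c\eps^2$, and (ii) holds.
\end{proof}

\section{Phase transitions with higher multiplicity and bounded Morse index}\label{sec:many}

\subsection{Layers near a maximum of the effective area}

Suppose that $\Sigma$ is splitting. By \eqref{eq:b}, one of the following rows applies, and in it $\rho^{-1}F'(rx,\eps)\to p(x)$ locally uniformly in $x$.
\[
\begin{array}{l|c|c|c}
 &r&\rho&p(x)\\ \hline
k\text{ odd},\ a<0;\ \text{ or }k\ge4\text{ even},\ ab_1<0&\eps^{2/k}&\eps^2&ax^k+b_1\\
b_1=0,\text{ with }k\ge4\text{ even},\ b_2\ne0,\text{ or }k\ge5\text{ odd},\ b_2<0&\eps^{2/(k-1)}&\eps^2r&ax^k+b_2x\\
H\equiv0,\ b_1=0>b_2&\eps^{1/2}&\eps^2r&b_2x
\end{array}
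\]
In each row $\eps^{2/3}\le r\to0$ and $\eps^{8/3}\le\rho\le\eps^2$, and there are $x_-<x_+$ with $p(x_-)>0>p(x_+)$. Put $t_\pm=rx_\pm$. By Lemma \ref{lemm:mu},
\begin{equation}\label{eq:crossing}
\mu=O(\rho)\ \text{ and }\ H=O(\eps^2)\ \text{ on }[t_-,t_+],\qquad\mp\mu(t)\ge c\rho\ \text{ for }t=t_\pm+o(r).
\end{equation}

Define $d_*$ by $\exp(-\sqrt2\,\eps^{-1}d_*\min_\Sigma\phi)=\eps^{2.9}$. The positions of the layers will range over the convex polytope
\[
\cP\triangleq\{\bt\in\RR^m:\ t_-\le t_1,\quad t_{j+1}-t_j\ge d_*\ \ (1\le j<m),\quad t_m\le t_+\}.
\]
The attraction between consecutive layers is measured by
\[
G_j\triangleq\frac{4A_0^2}{h_0\eps}\cdot\frac{\int_{\Sigma_{t_j}}\phi\,e^{-\sqrt2\delta_j}}{\int_{\Sigma_{t_j}}\phi},\qquad\delta_j(y)\triangleq\eps^{-1}\phi(y,t_j)(t_{j+1}-t_j),\qquad G_0=G_m\triangleq0 .
\]
If $t_{j+1}-t_j=d_*$, then $G_j=\eps^{1.9+o(1)}$. If $t_{j+1}-t_j\ge\eps\lambda$, then $G_j=O(\eps^\infty)$. The following is proven in Section \ref{sec:gluing}.

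\begin{prop}\label{prop:gluing}
Let $m$ be as in Theorem \ref{theo:main}(2). For small $\eps$ there are functions $u_\bt$ on $M$ and vectors $R(\bt)\in\RR^m$, continuous in $\bt\in\cP$, such that the following hold uniformly in $\bt$.
\begin{enumerate}
\item $R_j=\mu(t_j,\eps)+G_{j-1}-G_j+O(\eps^{2.7})$.
\item If $R(\bt)=0$, then $u_\bt$ solves \eqref{eq:ac} and $\ind(u_\bt)+\nul(u_\bt)\le m$.
\item The energy measure of $u_\bt$ converges to $mh_0$ times the area measure of $\Sigma$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{theo:main}(2)]
By Brouwer's theorem, the map sending $\bt$ to the point of $\cP$ nearest to $\bt+R(\bt)$ has a fixed point. There $R$ lies in the outer normal cone of $\cP$. Number the constraints defining $\cP$ by $0,\dots,m$. Then $R_j=\ell_j-\ell_{j-1}$, where $\ell_j\ge0$ vanishes unless the $j$-th constraint is an equality. Since $\eps^{2.7}=o(\rho)$, the numbers $T_j\triangleq\ell_j+G_j\ge0$ satisfy
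\begin{equation}\label{eq:tension}
T_j-T_{j-1}=\mu(t_j,\eps)+o(\rho).
\end{equation}
The points $t_j$ cut $[t_-,t_+]$ into $m+1$ intervals, also numbered $0,\dots,m$. Call $j$ \emph{long} if its interval has length at least $\eps\lambda$. In that case $T_j=O(\eps^\infty)$. Some index is long, because $r\gg\eps\lambda$. By \eqref{eq:crossing} and \eqref{eq:tension}, all $T_j$, and so all $G_j$, are $O(\eps^2)$. Therefore $t_{j+1}-t_j>d_*$ for $1\le j<m$.

Suppose that $t_1=t_-$, and let $j\ge1$ be the first long index. Then $t_1,\dots,t_j$ are all $t_-+o(r)$, so $T_j\ge T_0+c\rho/2$. This is a contradiction. If $t_m=t_+$, starting from the last long index gives $T_m<0$, again a contradiction. Thus every $\ell_j$ vanishes, and $R=0$.
\end{proof}

\subsection{Layers near distinct minima of the effective area}

\begin{prop}\label{prop:stable}
Suppose that $t_1<t_2<t_3<t_4$ tend to $0$ with $\eps$, that $(t_{j+1}-t_j)/(\eps\lambda)\to\infty$, and that $(-1)^jF'(t_j,\eps)\ge K\eps^5$. Then $\Sigma$ occurs with multiplicity two for a sequence of stable solutions.
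\end{prop}

\begin{proof}
The four layers are nonconstant on disjoint strips. By Lemma \ref{lemm:barrier},
\[
\underline u=U_{t_2}-U_{t_3}-1-\sigma\quad<\quad\overline u=U_{t_1}-U_{t_4}-1+\sigma,
\]
extended by constants, are a strict subsolution and a strict supersolution on $M$. A minimizer $u$ of $E_\eps$ among functions between them is a solution, and it touches neither. It is therefore stable, and $|u|\le1$ by the maximum principle.

Comparison with $\underline u+\sigma$ gives $E_\eps[u]\le2h_0|\Sigma|+o(1)$. On each curve $\{y=\text{const}\}$, the function $u$ passes from $-1+o(1)$ to $1-o(1)$ and back, within distance $o(1)$ of $\Sigma$. Since $e\ge\sqrt{2W(u)}\,|\nabla u|$, any limiting energy measure is at least $2h_0$ times the area measure of $\Sigma$. Equality follows.
\end{proof}

\section{Geometric applications}\label{sec:applications}

\begin{proof}[Proof of Corollary \ref{coro:iff}]
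For two-sided $\Sigma$, combine Theorems \ref{theo:known} and \ref{theo:main}. If $\Sigma$ is one-sided, let $\check M$ be the double cover of $M$ defined by mod $2$ intersection with $\Sigma$. The preimage of $\Sigma$ is $\check\Sigma$. Solutions lift, so necessity follows in the same way.

Conversely, let $\check\Sigma$ be splitting. Parametrize its foliation so that the deck transformation sends $t$ to $-t$. Then $F$ is even in $t$, and we may take $t_-=-t_+$. Let $m$ be even, and consider only $\bt$ with $t_{m+1-j}=-t_j$. Every step of Section \ref{sec:gluing} commutes with the deck transformation, so $u_\bt$ is invariant and $R_{m+1-j}=-R_j$. The map to which we applied Brouwer's theorem thus preserves this slice of $\cP$, and has a fixed point in it. The resulting solution descends to $M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:families}]
Let $\Sigma$ be two-sided and minimal for $g$, with a positive Jacobi field. For $g'$ near $g$, by \eqref{eq:iso}, the constant mean curvature hypersurfaces near $\Sigma$ are graphs in the coordinates $(y,t)$, parametrized by their mean height $t$. Let $H(t;g')$ be their mean curvature, and let $\Phi(t,g')=(H,\partial_tH,\partial_t^2H)$.

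Given a polynomial $q$, define $\psi$ by $(n-1)\partial_t\psi=\phi\,q(t)$ and $\psi|_{t=0}=0$. In the metric $\phi^2dt^2+e^{2\psi}g_t$, the slices have mean curvature $H(t)+q(t)$. Hence there are three symmetric tensors $h=(h_1,h_2,h_3)$ along which the derivative of $\Phi$ is invertible, throughout a neighborhood $\mathcal U$ of $(0,g)$.

For a path $(g^x)_{x\in[0,1]}$, the zeros of $(t,x,c)\mapsto\Phi(t,g^x+c\cdot h)$ with $(t,g^x+c\cdot h)\in\mathcal U$ form a $2$-manifold. Its projection to $c\in\RR^3$ has measure zero. So the paths that avoid the zeros of $\Phi$ in a smaller closed neighborhood of $(0,g)$ form an open dense set.

The space of pairs $(g,\Sigma)$ is second countable, so countably many such neighborhoods account for all pairs. Along a path in the intersection of the corresponding open dense sets, \eqref{eq:lapse} shows that every two-sided minimal hypersurface with a positive Jacobi field has order $2$. Theorems \ref{theo:known} and \ref{theo:main}(1) give (1).

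For (2), take metrics $g^c$, with $c$ in a disk in $\RR^2$, that equal $dt^2+e^{2\psi_c(t)}g_{S^{n-1}}$ on a collar of a small sphere, where $(n-1)\psi_c'=-t^3+c_1+c_2t$. Then
\[
\Phi(t,g^c)=(-t^3+c_1+c_2t,\ -3t^2+c_2,\ -6t)
\]
has a nondegenerate zero at the origin. This zero persists for nearby families, with $\partial_t^3H<0$. It corresponds to a separating hypersurface with $k=3$ and $a<0$, and Theorem \ref{theo:main}(2) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:potential}]
Let $\omega(y)=\alpha\cos y$, with $\alpha>0$ small, and $\theta(t)=\sin2t$. For a constant $B>0$ chosen below, put
\[
g=e^{2w}dt^2+e^{2\psi}dy^2,\qquad w=(1-\sin^6t)\,\omega(y-\theta(t)),\qquad\psi=B\int_0^te^{w(y,x)}\sin^9x\,dx .
\]
The integrand changes sign under $x\mapsto x+\pi$. Thus $g$ is an analytic metric on $(\RR/2\pi\mathbf Z)^2$, and $\psi\ge0$. We take its product with a flat $T^{n-2}$ of unit volume, which plays no role in the computations.

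The projection onto $\Sigma=\{t=0\}$ is $1$-Lipschitz, so $\Sigma$ minimizes area in its homology class. The slices have constant mean curvature $H=B\sin^9t$, and $\phi=e^w$. Since $D=\pi\alpha^2(1-\sin^6t)^2+O(t^{10})$, equations \eqref{eq:lapse} and \eqref{eq:F2} give
\begin{equation}\label{eq:ex02}
\tfrac d{dt}|\Sigma_t|=at^9+O(t^{10}),\quad a=B\int e^\omega dy,\qquad F_2'=-6\pi\alpha^2\kappa_2t^5+O(t^7).
\end{equation}

\emph{Step 1: the coefficient $F_4$.} Let $\mathsf K$ be the Gauss curvature. The area element of the parallel curves obeys $\partial_z^2\mathcal J=-\mathsf K\mathcal J$. So \eqref{eq:F4} involves at most two derivatives of $\mathsf K$. The curvature of $g$ agrees up to $O(t^6)$ with that of
\[
g^0=e^{2\omega(y-\theta(t))}dt^2+dy^2 .
\]
We may therefore compute $F_4$ in the metric $g^0$, at the cost of a smooth error that is $O(t^4)$.

For $g^0$ the slices are geodesics, and $V=\mathsf K=\mathsf K_0(y-\theta)$, where $\mathsf K_0=-\omega''-\omega'^2$ is even. Hence $\int V^2$ is independent of $t$. With all functions of $y$ evaluated at $y-\theta$,
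\[
\nabla^2\mathsf K(\nu,\nu)=\theta'^2e^{-\omega}(e^{-\omega}\mathsf K_0')'-\theta''e^{-2\omega}\mathsf K_0'+\omega'\mathsf K_0' .
\]
The middle term is odd. Therefore
\[
\mathcal A_4=\int\big(\mathsf K^2-\nabla^2\mathsf K(\nu,\nu)\big)=\text{const}-p_0\theta'^2,\qquad p_0=\int e^{-2\omega}\omega'\mathsf K_0'=\pi\alpha^2+O(\alpha^3)>0 .
\]
Next, $P_2=-\frac{\kappa_2}2\partial_\nu\mathsf K=\frac{\kappa_2}2\theta'e^{-\omega}\mathsf K_0'$ and $\mathcal A_2=-\int\mathsf K$. It follows that
\[
\frac{\kappa_2}2\delta\mathcal A_2(f_2)=\int P_2f_2=-\int f_2J_tf_2 .
\]
The function $f_2$ is $\kappa_2\theta'$ times a translate of a fixed function. Hence $\frac12\int f_2J_tf_2=q_0\kappa_2^2\theta'^2$, with $q_0\ge0$ depending only on $\alpha$. For $g^0$ we thus have $F_4=\text{const}-(\frac1{24}p_0\kappa_4+q_0\kappa_2^2)\theta'^2$. As $\theta'^2=4-16t^2+O(t^4)$, we obtain for $g$ that
\begin{equation}\label{eq:ex4}
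F_4'=\gamma_W\kappa_2^2\,t+O(t^3),\qquad\gamma_W\triangleq\frac43\,p_0\,\frac{\kappa_4}{\kappa_2^2}+32q_0>0 .
\end{equation}

\emph{Step 2: the two potentials.} By \eqref{eq:ex02} and \eqref{eq:ex4},
\[
F'=t\Big(Q_W(t^4,\kappa_2\eps^2)+O\big(|t|(t^8+\eps^4)\big)\Big),\qquad Q_W(X_1,X_2)\triangleq aX_1^2-6\pi\alpha^2X_1X_2+\gamma_WX_2^2 .
\]
Up to scaling, $\HH'^2$ is $\operatorname{sech}^4$ for the potential in (1) and $\operatorname{sech}^2$ for the potential in (2). Their normalized Fourier transforms are $(1+\frac{x^2}4)\frac{\pi x/2}{\sinh(\pi x/2)}$ and $\frac{\pi x/2}{\sinh(\pi x/2)}$. Expanding at $x=0$, we find respectively
\[
\frac{\kappa_4}{\kappa_2^2}=3+\frac{6(\pi^4-90)}{5(\pi^2-6)^2}\approx3.59\qquad\text{and}\qquad\frac{\kappa_4}{\kappa_2^2}=\frac{21}5 .
\]
The constants $\gamma_W$ do not depend on $B$. Choose $B$ so that $9\pi^2\alpha^4/a$ lies strictly between their two values.

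For the potential in (2), $Q_W$ is positive definite. Hence $F'/t\ge c\eps^4$ near $t=0$, and Proposition \ref{prop:sliding}(i) applies with $t_*=0$.

For the potential in (1), $\eps^{-9/2}F'(\eps^{1/2}x,\eps)\to x\,Q_W(x^4,\kappa_2)$. This polynomial has five simple real zeros, so it takes the signs $-,+,-,+$ at some points $x_1<x_2<x_3<x_4$. Proposition \ref{prop:stable} applies with $t_j=\eps^{1/2}x_j$.
\end{proof}

\section{Superimposed layers}\label{sec:gluing}

We now prove Proposition \ref{prop:gluing}. The interaction is that of the Jacobi--Toda system of \cite{dPKWY10,WW19a,CM20}. In contrast with \cite{dPKWY10}, it is much weaker here than the spectral gap of $J$, and this keeps the index bounded. As in \cite{MM02}, we first build approximate solutions of arbitrarily high order, so that a crude bound on the inverse suffices.

\subsection{Setup}

We say that a function is $\tO(\eps^\gamma)$ if it and all its derivatives $(\eps\partial_t)^i\nabla_y^l$ are $O(\eps^{\gamma'})$ for every $\gamma'<\gamma$, uniformly in $\bt\in\cP$. Powers of $\lambda$ are absorbed by this notation.

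A \emph{configuration} consists of normal graphs $\Gamma^j$ of functions $f^j=\tO(\eps^{1.9})$ over $\Sigma_{t_j}$, constants $R_j=\tO(\eps^{1.9})$, and a function $\psi=\tO(\eps^{2.9})$ supported in the strips $\{|t-t_j|\le C\eps\lambda\}$. Put $\iota_j=(-1)^{j-1}$, $U^j=U[\Gamma^j]$, $Z^j=Z[\Gamma^j]$, and
\[
u\triangleq-1+\sum_j\iota_j(U^j+1)+\psi,\qquad\cE\triangleq S(u)-\eps\sum_j\iota_jR_jZ^j .
\]
By the assumption on $m$, the function $u$ extends to $M$ by $\pm1$. By \eqref{eq:profile},
\begin{equation}\label{eq:error}
\cE=\eps\sum_j\iota_j(\cH[\Gamma^j]-R_j)Z^j+I+\big(\eps^2\Delta\psi-W'(u)+W'(u-\psi)\big)+\tO(\eps^6),
\end{equation}
where $I\triangleq\sum_j\iota_jW'(U^j)-W'(u-\psi)$.

We identify $\Gamma^j$ with $\Sigma_{t_j}$ by the graph map. On the $j$-th strip, the Fermi coordinates $(y_j,\eps s_j)$ of $\Gamma^j$ satisfy
\begin{equation}\label{eq:coords}
y_j=y+\tO(\eps),\qquad s_j=\eps^{-1}\big(\phi(y,t_j)(t-t_j)-f^j(y)\big)+\tO(\eps).
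\end{equation}
So $\tO$ bounds may equally be read in the coordinates $(y_j,s_j)$.

Let $\chi_j(t)$ be a partition of unity that passes from $\chi_j$ to $\chi_{j+1}$, symmetrically, on the interval of length $\eps$ centered at $\frac12(t_j+t_{j+1})$. On the support of $\chi_j$ we have $u-\psi=\iota_jU^j+\sum_{i\ne j}\eta_i$, where $\eta_i=\iota_i(U^i-\operatorname{sgn}s_i)$. There, by \eqref{eq:coords} and the choice of $d_*$,
\begin{equation}\label{eq:tails}
\eta_i=\tO(\eps^{1.45}),\qquad e^{-\sqrt2|s_j|}\eta_i=\tO(\eps^{2.9}),\qquad I=(2-W''(U^j))\sum_{i\ne j}\eta_i+O\Big(\sum_{i\ne j}\eta_i^2\Big).
\end{equation}
The middle estimate is a weighted bound on $\eta_i$ and its derivatives. In particular $I=\tO(\eps^{2.9})$.

\subsection{Approximate solutions}

\begin{lemm}\label{lemm:iteration}
For every $\gamma$ there is a configuration, continuous in $\bt$, with $\cE=\tO(\eps^\gamma)$ and
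\[
R_j=\mu(t_j,\eps)+G_{j-1}-G_j+\tO(\eps^{2.8}).
\]
\end{lemm}

\begin{proof}
Start with $\Gamma^j=\Gamma_{t_j}$, $R_j=\mu(t_j,\eps)$ and $\psi=0$. Then $\cE=I+\tO(\eps^6)=\tO(\eps^{2.9})$. We show how to improve $\cE=\tO(\eps^\gamma)$, for any $\gamma\ge2.9$, to $\cE=\tO(\eps^{\gamma+0.9})$.

\emph{Step 1: correcting $\psi$.} In the Fermi coordinates of $\Gamma^j$, set
\[
p_j(y)=h_0^{-1}\int\chi_j\cE\,\HH'\,ds,
\]
and solve $L\psi_j=-\chi_j\cE+p_j\HH'$ by \eqref{eq:green}. Then $p_j$ and $\psi_j$ are $\tO(\eps^\gamma)$. At $s$-distance $x$ from the support of $\chi_j$, the bound on $\psi_j$ gains a factor $e^{-\sqrt2x}$. We may thus cut $\psi_j$ off at $|s|\sim C'\lambda$, for a larger constant $C'$, with error $O(\eps^\infty)$.

At the same distance, $W''(u)-W''(\HH(s_j))$ is bounded by $\tO(\eps^{1.45})e^{\sqrt2x}$, by \eqref{eq:tails}. Also $(\eps^2\Delta-\partial_s^2)\psi_j=\tO(\eps^{\gamma+1})$. Adding $\sum\psi_j$ to $\psi$ therefore replaces $\cE$ by
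\[
\sum_jp_jZ^j+\tO(\eps^{\gamma+1}).
\]

\emph{Step 2: moving the layers.} By \eqref{eq:iso}, we can solve $J_{t_j}\dot f^j-\dot R_j=-\iota_j\eps^{-1}p_j$ with $\int\dot f^j=0$. Both unknowns are $\tO(\eps^{\gamma-1})$. Since $J_{t_j}\phi$ is constant, pairing with $\phi$ gives
\begin{equation}\label{eq:Rdot}
\dot R_j=\iota_j\eps^{-1}\int_{\Sigma_{t_j}}p_j\phi\Big/\int_{\Sigma_{t_j}}\phi .
\end{equation}
Add $\dot f^j$ to $f^j$ and $\dot R_j$ to $R_j$, keeping $\psi$ fixed as a function on $M$. The factor $\cH[\Gamma^j]-R_j$ in \eqref{eq:error} changes by $-\iota_j\eps^{-1}p_j+\tO(\eps^{\gamma+0.9})$. This cancels $p_jZ^j$.

The coordinate $s_j$ changes by $\tO(\eps^{\gamma-2})$, so $U^j$ and $Z^j$ change by $\tO(\eps^{\gamma-2})e^{-\sqrt2|s_j|}$. Since $\eps(\cH[\Gamma^j]-R_j)$ and $\psi$ are $\tO(\eps^{2.9})$, and by \eqref{eq:tails}, all other changes in \eqref{eq:error} are $\tO(\eps^{2.9}\eps^{\gamma-2})$. This is the claimed improvement. Each operation is continuous in $\bt$, and finitely many repetitions reach any given exponent.

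\emph{Step 3: the constants $R_j$.} All rounds after the first have $\gamma\ge3.8$, and change $R_j$ by $\tO(\eps^{2.8})$. In the first round, $p_j$ is computed from \eqref{eq:tails}. By \eqref{eq:coords}, the leading parts of the neighboring tails are
\[
\eta_{j-1}\sim\iota_jA_0e^{-\sqrt2(s_j+\delta_{j-1})},\qquad\eta_{j+1}\sim-\iota_jA_0e^{\sqrt2(s_j-\delta_j)},
\]
with relative error $\tO(\eps)$ and absolute error $O(\eps^\infty)$. The other tails, the quadratic terms, and the truncation by $\chi_j$ contribute $\tO(\eps^{2.9+1.45})$ to $p_j$. Replacing $U^j$ by $\HH(s_j)$ costs $\tO(\eps^{4.9})$. So \eqref{eq:identities} gives
\[
\iota_jh_0p_j=4A_0^2\big(e^{-\sqrt2\delta_{j-1}}-e^{-\sqrt2\delta_j}\big)+\tO(\eps^{3.9}),
\]
where the term of a missing neighbor is omitted. Insert this in \eqref{eq:Rdot}. Averaging over $\Sigma_{t_j}$ instead of $\Sigma_{t_{j-1}}$ alters $G_{j-1}$ by $O(t_j-t_{j-1})G_{j-1}=\tO(\eps^{2.9})$. Hence $\dot R_j=G_{j-1}-G_j+\tO(\eps^{2.9})$.
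\end{proof}

\subsection{Linear scheme}

The next computation adapts \cite[Section 5.2]{CM20} to several layers.

\begin{lemm}\label{lemm:coercive}
For any configuration and small $\eps$, if $\int_MwZ^j=0$ for all $j$, then
\[
\cQ(w)\triangleq\int_M\eps^2|\nabla w|^2+W''(u)w^2\ge c\eps^2\int_Mw^2 .
\]
\end{lemm}

\begin{proof}
Define $\Lambda$ by $e^{-\sqrt2\Lambda}=\eps^{1.25}$. The sets $\Omega_j=\{|s_j|\le\Lambda\}$ are disjoint, and $W''(u)\ge1$ outside of them. By \eqref{eq:crossing}, $H_{\Gamma^j}=\tO(\eps^{1.9})$. Together with \eqref{eq:tails}, this shows that on $\Omega_j$
\begin{equation}\label{eq:coefficients}
W''(u)-W''(\HH)=\eps^2VW'''(\HH)\JJ+O(\eps^{2.8}e^{\sqrt2|s|}),\qquad-\eps H_z=\eps^2Vs+O(\eps^{2.8}).
\end{equation}
Both quantities are $o(\eps)$. Let $\hat w=\mathcal J^{1/2}w$. Since $\mathcal J\to1$ and $\nabla_y\mathcal J\to0$ on $\Omega_j$, the contribution $\cQ_j$ of $\Omega_j$ to $\cQ(w)$ satisfies
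\[
\eps^{-1}\cQ_j\ge\int_{\Gamma^j}\int_{-\Lambda}^\Lambda\hat w_s^2-\eps H_z\hat w\hat w_s+W''(u)\hat w^2+(1-o(1))\eps^2|\nabla_y\hat w|^2-o(\eps^2)\hat w^2 .
\]
Write $\hat w=\zeta_j(y)\HH'+w^\perp$, with $\int_{-\Lambda}^\Lambda w^\perp\HH'\,ds=0$, and let $\|\cdot\|$ be the norm of $H^1(-\Lambda,\Lambda)$.

The operator $-L$ is nonnegative on $\RR$ with kernel $\RR\HH'$, and $W''(\HH)\to2$ at infinity. By compactness, $\int_{-\Lambda}^\Lambda(w_s^\perp)^2+W''(\HH)(w^\perp)^2\ge2c\|w^\perp\|^2$ for large $\Lambda$. Integrating by parts in the terms that contain $\zeta_j$ leaves only boundary terms, of size $O(\eps^{2.5})\zeta_j^2+O(\eps^{1.25})|\zeta_j|\|w^\perp\|$. Hence
\[
\int_{-\Lambda}^\Lambda\hat w_s^2+W''(\HH)\hat w^2\ge c\|w^\perp\|^2-o(\eps^2)\zeta_j^2 .
\]
Among the terms with the coefficients \eqref{eq:coefficients}, those that contain $w^\perp$ are $o(1)(\eps^2\zeta_j^2+\|w^\perp\|^2)$. By \eqref{eq:identities}, the others add up to $-(h_0V+o(1))\eps^2\zeta_j^2$. Finally, $\int|\nabla_y\hat w|^2ds\ge(h_0-o(1))|\nabla\zeta_j|^2$. Thus
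\[
\eps^{-1}\cQ_j\ge h_0\eps^2\int_{\Gamma^j}\big(|\nabla\zeta_j|^2-V\zeta_j^2\big)-o(\eps^2)\|\zeta_j\|_{H^1(\Gamma^j)}^2+\frac c2\int_{\Gamma^j}\|w^\perp\|^2 .
\]
On $\Sigma$, the operator $J$ is nonnegative and its kernel is spanned by a positive function. As $\Gamma^j\to\Sigma$ smoothly, the first integral is at least $c\|\zeta_j\|_{H^1}^2-C(\int\zeta_j)^2$. Summing over $j$,
\[
\cQ(w)\ge c\eps^2\int_Mw^2-C\eps^3\sum_j\Big(\int\zeta_j\Big)^2 .
\]
By the Cauchy--Schwarz inequality, $0=\int_MwZ^j=\eps(h_0-o(1))\int\zeta_j+o(\eps^{1/2})\|w\|_{L^2(M)}$. So the last term is $o(\eps^2)\int_Mw^2$.
\end{proof}

\subsection{Nonlinear scheme}

\begin{proof}[Proof of Proposition \ref{prop:gluing}]
Fix an integer $q>n/2+2$, and take the configuration of Lemma \ref{lemm:iteration} with $\gamma$ large. Let $\Pi$ be the $L^2$ projection onto the orthogonal complement of $Z^1,\dots,Z^m$. The Gram matrix of these functions is $\eps h_0|\Sigma|(\operatorname{Id}+o(1))$.

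By Lemma \ref{lemm:coercive}, the operator $\mathcal L=\Pi(-\eps^2\Delta+W''(u))$ is invertible on the range of $\Pi$, and its inverse has $L^2$ norm at most $C\eps^{-2}$. By elliptic regularity, $\mathcal L^{-1}\Pi$ has norm at most $\eps^{-C_2}$ on $H^q(M)$ for small $\eps$, with $C_2$ independent of $\gamma$. Since $H^q$ is an algebra and $\|\cE\|_{H^q}\le\eps^{\gamma-q-1}$, the map
\[
v\mapsto\mathcal L^{-1}\Pi\big(\cE-W'(u+v)+W'(u)+W''(u)v\big)
\]
is a contraction of the ball of radius $\eps^{\gamma/2}$ in $H^q$, once $\gamma$ is large. Its fixed point $v$ is continuous in $\bt$.

The function $u_\bt=u+v$ satisfies $\Pi S(u_\bt)=0$. That is, $S(u_\bt)=\eps\sum_j\iota_jR_j(\bt)Z^j$, where $R_j(\bt)$ differs by $O(\eps^3)$ from the constant in Lemma \ref{lemm:iteration}. This proves (1), and (3) is clear from the form of $u_\bt$.

If $R(\bt)=0$, then $u_\bt$ solves \eqref{eq:ac}. As $|u_\bt|\le1+o(1)$, the maximum principle gives $|u_\bt|\le1$. Finally, $\|v\|_{L^\infty}=o(\eps^2)$, so Lemma \ref{lemm:coercive} also holds for $u_\bt$. The second variation is thus positive definite on a subspace of codimension $m$, which proves (2).
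\end{proof}

\end{document}
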